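# The price of dominant strategies in multi-item auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how much revenue is lost by requiring dominant-strategy rather than Bayesian incentive compatibility. Bidders are independent, but each bidder's values may be arbitrarily correlated across items. The loss is a factor of at most 3.15 for additive bidders and at most 15 for unit-demand bidders. Beyond these classes it is unbounded. With $r$ the smaller of the numbers of bidders and items, the worst-case factor is $\Theta(\log\log r/\log\log\log r)$ for additive bidders with demand constraints, $\Theta(\sqrt{\log r})$ for gross-substitutes, submodular and XOS bidders, and $\Theta(\log r)$ for subadditive and general bidders.

## 1. Introduction

A seller has $m$ items and $n$ quasi-linear bidders. Bidder $i$ draws a type $t_i$ from a known distribution $f_i$ on a finite set $T_i$, independently of the others. A type is a monotone valuation on sets of items, with value 0 for the empty set. Mechanisms may randomize, and bidders maximize expected utility.

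A mechanism is **DSIC** if, for all reports of the others, truth-telling maximizes a bidder's expected utility and makes it nonnegative. It is **BIC** if this holds on average over the other bidders' types. Let $D$ and $B$ be the optimal DSIC and BIC revenues, and let $r=\min(n,m)$.

These are the standard definitions, as in Yao [Y15]. Taking expectations over the mechanism's coins is essential here, since deterministic mechanisms lose an unbounded factor even with one bidder [BCKW10, HN13].

For one item, $B=D$ [M81]. Yao [Y15] asked how much larger $B$ can be with several items.

### Previous results

*Upper bounds assume independence across items.* Under that assumption:

- Yao [Y15] proved $B\le 9D$ for additive bidders. Cai, Devanur and Weinberg [CDW16] improved this to $8D$.
- Constant bounds hold for unit-demand bidders [CMS10, CDW16] and XOS bidders [CZ17].
- An $O(\log\log m)$ bound holds for subadditive bidders [DKL20].

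For arbitrarily correlated items, the general constructions [BGGM10, A11, CDW12, BMMP24] give mechanisms that are only BIC. I know of no published bound on $B/D$ in this setting beyond the trivial factor $n$.

*Known lower bounds for independent bidders are constants.* For example, Yao [Y17] exhibits a gap of 2%. Unbounded gaps were known when different bidders' values are correlated [CM88, FLLT18]. To my knowledge, no unbounded gap was known for independent bidders in any valuation class.

### New results

A bidder is *demand-constrained* if, for a public number $k_i$, her value for a set is the sum of her $k_i$ largest item values in it. Unit demand is the case $k_i=1$. A valuation is *XOS* if it is a maximum of nonnegative additive valuations.

**Theorem 1.** For arbitrary independent type distributions:

- **(a)** Additive bidders satisfy $B\le\frac32(1+\ln 3)D\le3.15D$.
- **(b)** Unit-demand bidders satisfy $B\le15D$. Bidders with demands at most $k$ satisfy $B=O(\log k/\log\log k)\,D$.
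- **(c)** Demand-constrained bidders satisfy $B=O(\log\log r/\log\log\log r)\,D$.
- **(d)** XOS bidders satisfy $B=O(\sqrt{\log r})\,D$.
- **(e)** General bidders satisfy $B\le\frac43(3+\ln 4r)D$.

**Theorem 2.** For every integer $g\ge2$ there are instances with $B\ge gD/28>0$ of each of the following kinds.

- **(i)** All bidders have the same demand $k\le g^{2g}$, and $n,m\le 2^{g^{O(g)}}$.
- **(ii)** Every valuation is a multiple of a matroid rank function, and $n,m\le2^{O(g^2)}$.
- **(iii)** Every valuation is subadditive, and $n,m\le2^{O(g)}$.

Multiples of matroid rank functions are gross substitutes, hence submodular and XOS. So every bound in Theorem 1 is tight up to a constant factor.

| Valuations | Worst-case $B/D$ |
|---|---|
| additive; unit-demand | $\Theta(1)$ |
| demands at most $k$ | $\Theta(\log k/\log\log k)$ |
| arbitrary demand constraints | $\Theta(\log\log r/\log\log\log r)$ |
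| gross substitutes; submodular; XOS | $\Theta(\sqrt{\log r})$ |
| subadditive; general | $\Theta(\log r)$ |

Part (a) also improves the factor 8 for independent items. I do not claim that the constants are optimal or that the mechanisms are computationally efficient.

### Approach

The starting point is an idea of Bhattacharya, Goel, Gollapudi and Munagala [BGGM10]. They relax the supply constraints to hold in expectation, which gives each bidder a separate menu of lotteries. They then round so that every lottery and every price shrinks by *exactly the same factor*. This preserves all incentive constraints.

Their scaling is exact only on average over the other bidders, so the result is BIC. They do not consider the class of randomized DSIC mechanisms studied here. We make the scaling work profile by profile in two ways: by withdrawing and repricing options (Section 3), and by charging scaling errors to an affine maximizer (Sections 4 and 5). Section 6 shows that the resulting losses are unavoidable.

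## 2. Preliminaries

For a lottery $y$ over bundles, write $v(y)=\mathbb E_{S\sim y}v(S)$.

In a truthful single-bidder menu, we may assume that expected payments are nonnegative. If the smallest is $-c<0$, every type has utility at least $c$, so all payments can be raised by $c$. This applies both to the interim menus of a BIC mechanism and to the menus of a DSIC mechanism at each fixed $t_{-i}$.

Fix an optimal BIC mechanism. Let $\pi_i(s)$ and $p_i(s)\ge0$ be bidder $i$'s lottery and expected payment when she reports $s$, averaged over the other bidders. Let $x_{ij}(s)$ be the probability that $\pi_i(s)$ contains item $j$. Then $B=\sum_i\mathbb E\,p_i(t_i)$, and

$$u_i(t):=t(\pi_i(t))-p_i(t)\ \ge\ \max\{0,\ t(\pi_i(s))-p_i(s)\}\qquad(s,t\in T_i),\tag{1}$$

$$\sum_i\mathbb E\,x_{ij}(t_i)\le1\qquad\text{for every item }j.\tag{2}$$

For demand-constrained bidders, we may assume that bidder $i$ never receives more than $k_i$ items. Indeed, keeping only the best $k_i$ items for her reported type preserves truthful values and can only lower the value of a lie. Values are then linear in the marginals.

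By integrality of the bipartite $b$-matching polytope, every nonnegative matrix $(x'_{ij})$ with $\sum_jx'_{ij}\le k_i$ and $\sum_ix'_{ij}\le1$ is the matrix of marginals of a random allocation that respects the demands. Call such a matrix *feasible*.

## 3. Withdrawing and repricing options

When an option is withdrawn from a menu, its buyers move to other options and may congest them. Raising prices prevents this. The following lemma adapts the type-matching technique of [HKM11, BH11].

**Lemma 3.** Fix a bidder $i$ and a set $G\subseteq T_i$. There are prices $p'(s)\ge p_i(s)$ for $s\in G$ with the following property. If the bidder may buy one lottery $\pi_i(s)$, $s\in G$, at price $p'(s)$, or buy nothing, then under suitable random tie-breaking she buys each $s\in G$ with probability exactly $f_i(s)$.

*Proof.* Drop the index $i$, and put $a_{ts}=t(\pi(s))-p(s)$. Consider the linear program

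$$\max\sum_{t\in T,\,s\in G}a_{ts}z_{ts}\quad\text{subject to}\quad\sum_sz_{ts}\le f(t),\quad\sum_tz_{ts}\le f(s),\quad z\ge0.$$

Among its optimal solutions, choose one maximizing $\sum_sz_{ss}$.

Suppose column $s$ is slack. Then $z_{ss}<f(s)$, so either row $s$ is slack or $z_{ss'}>0$ for some $s'\ne s$. Increase $z_{ss}$ slightly, and in the second case decrease $z_{ss'}$ by the same amount. By (1) the objective does not decrease, which contradicts the choice of $z$. So all columns are tight.

Let $U_t,h_s\ge0$ be optimal dual variables, and set $p'(s)=p(s)+h_s$. Then $U_t\ge t(\pi(s))-p'(s)$, with equality when $z_{ts}>0$. Also $U_t=0$ when row $t$ is slack. Hence it is optimal for type $t$ to buy $s$ with probability $z_{ts}/f(t)$ and otherwise to buy nothing. ∎

### Proof of Theorem 1(b)

We combine Lemma 3 with an online contention resolution rule in the spirit of [A11, FSZ16]. The rule accepts or rejects a whole vector of marginals. See [CQT19] for related offline rounding.

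Say that a number has *class* $h\in\{0,1,\dots\}$ if it lies in $(2^{-h-1},2^{-h}]$. Put

$$\mu_{jh}=\sum_i\mathbb E\big[x_{ij}(t_i)\,\mathbf 1\{x_{ij}(t_i)\text{ has class }h\}\big].$$

By (2), $\sum_h\mu_{jh}\le1$. For a parameter $\xi>1$, define

$$c_{jh}=\frac{(\xi-1)\mu_{jh}+2^{-h}\ln(4k2^h)}{\ln\xi},\qquad L=2+\frac{\xi-1+2\ln 8k}{\ln\xi}.$$

Then $\sum_h(c_{jh}+2^{-h})\le L$ for every $j$.

**The mechanism.** Visit the bidders in order. Each selects at most one vector $x_i(s)$. The *$(j,h)$-load* is the sum of the class-$h$ entries in coordinate $j$ of the vectors selected so far.

Call $s\in T_i$ *open* if, for every $j$ with $x_{ij}(s)>0$, the $(j,h)$-load is at most $c_{jh}$, where $h$ is the class of $x_{ij}(s)$. Offer bidder $i$ the menu of Lemma 3 for the open types, scaled by $1/L$. That is, selecting $s$ gives her marginals $x_i(s)/L$ at price $p'(s)/L$.

Each final $(j,h)$-load is at most $c_{jh}+2^{-h}$. So the promised marginals form a feasible matrix, which we implement at the end. A bidder's report does not affect her menu, and she receives a best option from it. The mechanism is therefore DSIC.

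**Revenue.** By Lemma 3, the selections have the same law as the following process: draw independent $s_i\sim f_i$, and select $s_i$ if it is open.

Fix $i$, $s$ and $j$, with $x_{ij}(s)$ of class $h$. Let $Y$ be $2^h$ times the sum of those $x_{i'j}(s_{i'})$, $i'<i$, that have class $h$. This is a sum of independent variables in $[0,1]$, with mean at most $2^h\mu_{jh}$. Hence $\mathbb E\,\xi^Y\le\exp((\xi-1)2^h\mu_{jh})$, and Markov's inequality gives

$$\Pr[(j,h)\text{-load}>c_{jh}]\le\Pr[Y>2^hc_{jh}]\le\frac1{4k2^h}\le\frac{x_{ij}(s)}{2k}.$$

Summing over $j$ shows that $s$ is open with probability at least $1/2$. The revenue is therefore at least $\sum_{i,s}f_i(s)p_i(s)/(2L)=B/(2L)$.

For $k=1$, taking $\xi=4$ gives $2L<15$. In general, $\xi=\ln8k$ gives $L=O(\log k/\log\log k)$. ∎

## 4. Approximate scaling

Fix $\lambda\in(0,1]$. A *$\lambda$-rounding* assigns to each profile $t$ a random allocation $y(t)$ such that

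$$v(y_i(t))\le\lambda\,v(\pi_i(t_i))\qquad\text{for all }i\text{ and all }v\in T_i.$$

It need not be truthful. Its loss is

$$\mathrm{Loss}(t)=\sum_i\big[\lambda t_i(\pi_i(t_i))-t_i(y_i(t))\big],$$

and every summand is nonnegative.

**Lemma 4.** Every $\lambda$-rounding satisfies

$$\mathbb E\Big[\Big(\tfrac23\lambda\sum_ip_i(t_i)-\mathrm{Loss}(t)\Big)^+\Big]\le D\ln3.$$

The proof uses affine maximizers over lotteries [DD09]. Discounting prices to absorb errors is a known device (see [RW15]), as is integrating over the discount [CTT19].

*Proof.* Add a null option $\bot$ with the empty lottery and price 0. Let $\Omega$ be the set of pairs $(y,s)$, where $y$ is a random allocation, $s\in\prod_i(T_i\cup\{\bot\})$, and

$$v(y_i)\le\lambda v(\pi_i(s_i))\qquad\text{for all }i\text{ and all }v\in T_i.$$

This is a finite union of polytopes, and it does not depend on the reports. For $\alpha>0$, let

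$$\Phi_t(\alpha)=\max_{(y,s)\in\Omega}\sum_i\big[t_i(y_i)-\alpha\lambda p_i(s_i)\big].$$

Consider the mechanism that picks a maximizer $(y,s)$, allocates according to $y$, and charges bidder $i$

$$\Phi_{(0,t_{-i})}(\alpha)-\Phi_t(\alpha)+t_i(y_i),$$

where $0$ is the zero valuation. Under any report, her utility is the true objective at the chosen pair minus $\Phi_{(0,t_{-i})}(\alpha)$. Truth-telling maximizes this and makes it nonnegative. So the mechanism is DSIC.

Emptying her bundle and replacing $s_i$ by $\bot$ gives another member of $\Omega$. Hence

$$\Phi_{(0,t_{-i})}(\alpha)\ge\Phi_t(\alpha)-t_i(y_i)+\alpha\lambda p_i(s_i),$$

so she pays at least $\alpha\lambda p_i(s_i)$. Write $R_t(\alpha)=\lambda\sum_ip_i(s_i)\ge0$ for the chosen $s$. We have shown that $\mathbb E\,R_t(\alpha)\le D/\alpha$.

The function $\Phi_t$ is convex and piecewise linear, with derivative $-R_t$ almost everywhere. Thus $\Phi_t(1/3)-\Phi_t(1)\ge0$, and

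$$\mathbb E[\Phi_t(1/3)-\Phi_t(1)]=\int_{1/3}^1\mathbb E\,R_t(\alpha)\,d\alpha\le D\ln3.$$

By (1), $\Phi_t(1)\le\lambda\sum_iu_i(t_i)$. Since $(y(t),t)\in\Omega$,

$$\Phi_t(1/3)\ge\lambda\sum_iu_i(t_i)+\tfrac23\lambda\sum_ip_i(t_i)-\mathrm{Loss}(t).$$

Subtracting proves the lemma. ∎

### Proof of Theorem 1(a)

Write $t_{ij}$ for bidder $i$'s value for item $j$. For each item $j$, visit the bidders in decreasing order of $t_{ij}$. Give bidder $i$ probability $x_{ij}(t_i)$ of receiving it, or whatever probability remains if that is less. This is a 1-rounding.

Put $X_i=x_{ij}(t_i)\mathbf 1\{t_{ij}>\theta\}$. The loss on item $j$ is $\int_0^\infty(\sum_iX_i-1)^+d\theta$.

For numbers in $[0,1]$ we have $\sum_iX_i-1\le\sum_{i<i'}X_iX_{i'}$, because the inequality is multilinear and holds on $\{0,1\}^n$. By independence,

$$\mathbb E\Big(\sum_iX_i-1\Big)^+\le\sum_{i<i'}\mathbb EX_i\,\mathbb EX_{i'}.\tag{3}$$

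Now $\mathbb EX_i$ is the probability that the BIC mechanism gives $j$ to $i$ and $t_{ij}>\theta$. Run that mechanism twice independently, on profiles $t$ and $t'$. The right side of (3) is the probability that both runs give $j$ to a bidder of value above $\theta$, with the first winner having the smaller index.

Let $i_0$ be the first index with $t_{i_0j}>\theta$. The event just described implies that $i_0$ exists and that $t'_{i'j}>\theta$ for some $i'>i_0$. Conditioned on $i_0$, the later coordinates of $t$ and of $t'$ have the same law. So (3) is at most the probability that two or more bidders have $t_{ij}>\theta$.

Integrate over $\theta$ and sum over $j$. This bounds $\mathbb E\,\mathrm{Loss}$ by the revenue of separate second-price auctions, which is at most $D$. Lemma 4 now gives $\frac23B-D\le D\ln3$. ∎

## 5. The remaining upper bounds

We use a core–tail split, as in [LY13]. If $D=0$, all valuations vanish, so assume $D>0$.

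Call a type *low* if it values the grand bundle at most $4D$, and *high* otherwise. Let $\mathcal E$ be the event that all bidders are low. Offering the grand bundle at price $4D$ to the bidders in turn earns at most $D$, so $\Pr[\mathcal E]\ge3/4$.

Split $B=B_{\rm low}+B_{\rm high}$ according to the type that pays, and put

$$W=\sum_i\mathbb E\big[t_i(\pi_i(t_i))\mathbf 1\{t_i\text{ low}\}\big].$$

By (1), $B_{\rm low}\le W$.

**Lemma 5.** $B_{\rm high}\le\frac43D$ and $W\le\frac43(2+\ln4r)D$.

*Proof.* Visit the bidders in order. Offer each the menu of Lemma 3 for her high types, and stop at the first purchase. This is DSIC. When reached, bidder $i$ buys with probability $\Pr[t_i\text{ high}]$. So every bidder is reached with probability at least $\Pr[\mathcal E]$, and $D\ge\frac34B_{\rm high}$.

For the second bound we add a surcharge to VCG, in the spirit of [MV08]. Let $\mathrm{OPT}(t)$ be the optimal welfare, and let $\omega_i(t)$ be bidder $i$'s VCG utility. At most $r$ of the $\omega_i$ are positive.

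Fix $\theta>0$. Give each bidder with $\omega_i\ge\theta$ her VCG bundle at her VCG price plus $\theta$, and give the others nothing. This is DSIC, so $\sum_i\Pr[\omega_i\ge\theta]\le\min(r,D/\theta)$.

On $\mathcal E$, every $\omega_i$ is at most $4D$. Since $\mathrm{OPT}$ equals the VCG revenue plus $\sum_i\omega_i$,

$$\mathbb E[\mathrm{OPT}\cdot\mathbf 1_{\mathcal E}]\le D+\int_0^{4D}\min(r,D/\theta)\,d\theta=(2+\ln4r)D.$$

Finally, $W$ is at most the expected optimal welfare of the low bidders alone. Redrawing each high bidder's type conditioned on being low, and adding her back, can only increase this welfare. Hence $W\le\mathbb E[\mathrm{OPT}\mid\mathcal E]$, and the bound follows. ∎

Adding the two bounds proves **Theorem 1(e)**.

Say that a $\lambda$-rounding has *error $\delta$* if, for all $i$ and $t_i$,

$$\mathbb E_{t_{-i}}\,t_i(y_i(t))\ge(1-\delta)\lambda\,t_i(\pi_i(t_i)).$$

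Then $\mathbb E[\mathrm{Loss}\cdot\mathbf 1_{\mathcal E}]\le\lambda\delta W$. By independence, $\mathbb E[\mathbf 1_{\mathcal E}\sum_ip_i(t_i)]\ge\frac34B_{\rm low}$. So Lemma 4 gives $\frac12\lambda B_{\rm low}\le D\ln3+\lambda\delta W$. With Lemma 5, this yields

$$B=O\big(1/\lambda+\delta\ln4r\big)\,D.\tag{4}$$

**Proof of Theorem 1(d).** Independently, each bidder requests a bundle drawn from $\pi_i(t_i)$ with probability $\lambda$, and otherwise requests nothing. She receives the requested items that nobody else requests. By monotonicity, this is a $\lambda$-rounding.

Condition on her type and her request $S$. By (2), each item of $S$ is lost with probability at most $\lambda$. An XOS valuation dominates an additive valuation that agrees with it on $S$, so the error is at most $\lambda$. Take $\lambda=(\ln4r)^{-1/2}$ in (4). ∎

**Proof of Theorem 1(c).** Let $L\ge3$ and $\lambda=1/(L+1)$. Use marginals $\lambda x_{ij}(t_i)$ on each item $j$ with $\sum_ix_{ij}(t_i)\le L+1$, and discard the other items. This matrix is feasible, so it defines a $\lambda$-rounding.

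Given $t_i$, item $j$ is discarded only if $\sum_{i'\ne i}x_{i'j}(t_{i'})>L$. By (2) and the Chernoff bound, this has probability at most $\delta=(e/L)^L$. Some $L=O(\log\log r/\log\log\log r)$ makes $\delta\ln4r\le1$, and (4) applies. ∎

## 6. Lower bounds

As in the single-bidder constructions of [BCKW10, HN13], types come in levels, with doubling values and halving probabilities. To earn revenue from many levels, a seller must make each level's lotteries less attractive to the higher levels.

In our instances, higher types carry random *tests* that reduce their values for lower-level bundles. An interim lottery can lose value under every test at once. At a fixed profile, however, there are tests under which only a few bidders' bundles can lose value.

### 6.1 A common framework

Fix $g\ge2$ and put $d=g^2$. Each bidder has a public *position* $a\in[d]$. A *test* for position $a$ is a $g$-element subset of $[d]$ containing $a$. There are $k=\binom{d-1}{g-1}\le g^{2g}$ such tests.

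Each construction specifies:

- a number $\Delta\in(0,1]$ such that $K=g/\Delta$ is an integer;
- a finite set $\Sigma$ of *seeds*;
- a multiple $C$ of $4g$ with $C|\Sigma|\ge k$.

The items are partitioned into identical *markets*. For $\ell=1,\dots,K$ there are $C2^{K-\ell}$ markets of *level* $\ell$, making $H=C(2^K-1)$ in total. There are $H/(4g)$ bidders in each position, so $n=gH/4$.

A *label* is a pair $e=(c,\sigma)$ of a market and a seed. Its level is that of $c$.

**Types.** Each bidder independently draws a uniform label $e=(c,\sigma)$, and we say that she is *in market $c$*. For every label $e'$ she also draws an independent uniform test $Q_{e'}$ for her position. Let $Z_\ell$ be her list of tests for the labels of level less than $\ell$.

If $e$ has level $\ell$, her type is $(e,Z_\ell)$ and her valuation is $2^\ell v_{e,Z_\ell}$. Level $\ell$ has probability $\kappa2^{-\ell}$, where $\kappa=C2^K/H$.

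Let $A_c$ be the set of positions of the bidders in market $c$. A market contains $g/4$ bidders in expectation. The union bound and Markov's inequality give the following.

> **(∗)** Fix a bidder in market $c$ and a test $Q$. With probability at least $3/4$, no other bidder in $c$ has her position in $Q$. With probability at least $1/2$, this holds and also $|A_c|\le g$.

Each construction defines the valuations $v_{e,Z_\ell}$, and also auxiliary valuations $w_{Z_\ell}$ for $1\le\ell\le K+1$. They depend on the position and take values in $[0,1]$. They will satisfy three properties, in which $\ell$ denotes the level of $e=(c,\sigma)$.

**(P1)** $w_{Z_\ell}\le v_{e,Z_\ell}$ and $w_{Z_\ell}\le w_{Z_{\ell+1}}$.

**(P2)** For each market $c$ and $g$-set $Q$, there is a family $\mathcal I(c,Q)$ of nonempty, pairwise intersecting bundles, the same for all bidders, such that

$$v_{e,Z_\ell}(S)\le w_{Z_{\ell+1}}(S)+\Delta\,\mathbf 1\{S\in\mathcal I(c,Q_e)\}\qquad\text{for all }S.$$

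**(P3)** There are a number $\beta\ge1/2$ and an allocation rule that uses only positions and labels, with the following property. Let $S_{e'}$ be a bidder's random bundle when she reports label $e'$ and the others are truthful. Then, for each of her types $(e,Z_\ell)$,

$$\mathbb E\,v_{e,Z_\ell}(S_e)=\beta,\qquad\mathbb E\,v_{e,Z_\ell}(S_{e'})\le\beta-\Delta/2\quad\text{for }e'\ne e.$$

In particular, a bidder's valuation determines her label.

**Proposition 6.** Under (P1)–(P3), $B\ge\kappa ng/2$ and $D\le14\kappa n$.

*Proof.* **BIC revenue.** Use the rule in (P3), and charge $2^\ell\Delta/2$ for reporting a label of level $\ell$. This is an all-pay mechanism, as in [BGGM10]. Truth-telling gives a level-$\ell$ type utility $2^\ell(\beta-\Delta/2)\ge0$. Any other label gives her at most this much even before payment. So the mechanism is BIC. Its revenue is $n\kappa K\Delta/2=\kappa ng/2$.

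**DSIC revenue.** For each nonempty $A\subseteq[d]$, fix a cover of $A$ by $\lceil|A|/g\rceil$ sets of size $g$. For $a\in A$, let $Q(A,a)$ be a member of this cover that contains $a$.

Take a DSIC mechanism with nonnegative expected payments. Fix a bidder $i$, in position $a$, and fix $t_{-i}$. She faces a menu of pairs $(y,P)$ of a lottery and a price, to which we add $(\emptyset,0)$.

For each market $c$, put $Q_c^*=Q(A,a)$, where $A$ consists of $a$ and the positions of the other bidders in $c$. This test does not depend on her type.

Draw her full list of tests, and define

$$U_\ell=\max_{(y,P)\text{ in the menu}}\big[w_{Z_\ell}(y)-2^{-\ell}P\big].$$

By (P1) and $P\ge0$, we have $0\le U_1\le\dots\le U_{K+1}\le1$.

For a label $e=(c,\sigma)$ of level $\ell$, let $(y_e,P_e)$ be the option assigned to type $(e,Z_\ell)$. Put

$$J_e=2^{-\ell-1}P_e-\Delta\Pr_{S\sim y_e}[S\in\mathcal I(c,Q_c^*)].$$

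Truthfulness and (P1) give $v_{e,Z_\ell}(y_e)-2^{-\ell}P_e\ge U_\ell$. So whenever $Q_e=Q_c^*$, (P2) gives

$$U_{\ell+1}\ge w_{Z_{\ell+1}}(y_e)-2^{-\ell-1}P_e\ge U_\ell+J_e.\tag{5}$$

Let $\Lambda\ge k$ be the number of labels of level $\ell$, and condition on $Z_\ell$. The numbers $J_e$ for these labels are now fixed. The events $Q_e=Q_c^*$ are independent, and each has probability $1/k\ge1/\Lambda$. If exactly $h$ of these labels have $J_e>\theta$, where $\theta>0$, then (5) implies

$$\Pr[U_{\ell+1}-U_\ell>\theta\mid Z_\ell]\ge1-\exp(-h/\Lambda)\ge\frac h{2\Lambda}.$$

Integrating over $\theta$ gives

$$\mathbb E[U_{\ell+1}-U_\ell\mid Z_\ell]\ge\tfrac12\operatorname{avg}_eJ_e^+\ge\tfrac12\operatorname{avg}_eJ_e,$$

where the averages are over the labels of level $\ell$. The increments of $U$ sum to at most 1, so $\sum_\ell\mathbb E\operatorname{avg}_eJ_e\le2$.

Her expected payment is $\sum_\ell\kappa2^{-\ell}\,\mathbb E\operatorname{avg}_eP_e$. Multiply the last inequality by $2\kappa$ and average over $t_{-i}$ to get

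$$\mathbb E[\text{payment of }i]\le4\kappa+2\Delta\,\mathbb E\big[2^{\ell_i}\mathbf 1\{S_i\in\mathcal I(c_i,Q(A_{c_i},a_i))\}\big].\tag{6}$$

Here $a_i,c_i,\ell_i,S_i$ are her position, market, level and allocated bundle.

Allocated bundles are disjoint, so at most one bidder receives a member of any given family $\mathcal I(c,Q)$. Hence at most $\lceil|A_c|/g\rceil$ bidders in market $c$ have indicator 1 in (6). The expectation of this number is at most $5/4$. Summing (6) over the bidders gives

$$D\le4\kappa n+2\Delta\cdot\frac54\sum_{\ell=1}^K2^\ell\,C2^{K-\ell}=4\kappa n+\frac52g\kappa H=14\kappa n.\qquad∎$$

So $B\ge gD/28$ whenever (P1)–(P3) hold. It remains to give the three constructions.

### 6.2 Demand constraints: Theorem 2(i)

Use a single seed, so that labels are markets. Take $C=4gk$ and $\Delta=1/k$, so that $K=gk$. Market $c$ has one item $(c,R)$ for each $g$-set $R\subseteq[d]$.

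For a bidder in position $a$, let $N(Z_\ell)$ be the set of items $(c',R)$ such that $c'$ has level less than $\ell$, $a\in R$, and $R\ne Q_{c'}$. Let $N(c,Z_\ell)$ consist of these items together with the $k$ items $(c,R)$ with $a\in R$. Define

$$w_{Z_\ell}(S)=\frac{\min(k,|S\cap N(Z_\ell)|)}k,\qquad v_{c,Z_\ell}(S)=\frac{\min(k,|S\cap N(c,Z_\ell)|)}k.$$

These valuations have demand $k$, and (P1) is immediate.

We have $N(c,Z_\ell)\subseteq N(Z_{\ell+1})\cup\{(c,Q_c)\}$. So (P2) holds when $\mathcal I(c,Q)$ is the family of bundles containing the item $(c,Q)$.

For (P3), give item $(c,R)$ to a bidder if she is the only bidder in $c$ whose position lies in $R$. By symmetry and (∗), a bidder receives each of her $k$ items in her reported market with the same probability $\beta\ge3/4$. Her expected normalized value is:

- $\beta$ if she reports her own market;
- $\beta(1-1/k)\le\beta-\Delta/2$ if she reports a market of lower level;
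- 0 if she reports any other market.

Finally, $K\le g^{2g+1}$, so $n,m\le2^{g^{O(g)}}$. ∎

### 6.3 Matroid ranks and subadditive valuations: Theorem 2(ii) and (iii)

We need bundles that are disjoint only when the bidders agree on a common state. This pattern appears in Nisan's set-packing lower bound [N02].

**Bundles.** Choose a prime $q$ with $4g<q\le8g$. Let $\Sigma$ be the set of polynomials over $\mathbb F_q$ of degree less than $2g$. Two distinct such polynomials differ at more than $2g$ points.

We have $|\Sigma|=q^{2g}\ge(d+1)^g\ge k$. So we may take $C=4g$, and we may assign distinct polynomials $\psi_A\in\Sigma$ to the sets $A\subseteq[d]$ with $|A|\le g$.

A market has $q^3$ main items, indexed by $\mathbb F_q^3$. It also has $dq^2$ further items $\mathrm{tag}(a,x,z)$, with $a\in[d]$ and $x,z\in\mathbb F_q$. Suppose $|A|\le g$ and $a$ is the $\iota$-th smallest element of $A$. For $\sigma\in\Sigma$, define

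$$F(a,A,\sigma)=\{(x,z,z\psi_A(x)+\iota):x,z\in\mathbb F_q\}\ \cup\ \{\mathrm{tag}(a,x,\sigma(x)):x\in\mathbb F_q\}.$$

Write $F_c(a,A,\sigma)$ for its copy in market $c$. Every such bundle has size $b=q^2+q\le72g^2$. Within one market, the following hold.

- **(F1)** Bundles with the same $A$ and different positions are disjoint.
- **(F2)** Bundles $F,F'$ with the same position and different pairs $(A,\sigma)$ satisfy $|F\setminus F'|\ge2g$. Use the main items with $z=1$ if the sets differ, and the tags if the seeds differ.
- **(F3)** Two bundles not covered by (F1) share at least $2g$ items. If $A\ne A'$, each $x$ with $\psi_A(x)\ne\psi_{A'}(x)$ gives a common main item. If the sets and the positions both agree, all $q^2$ main items are common.

**Matroids.** Let $N$ be a set of items. Let $\mathcal X$ be a family of $b$-subsets of $N$, called *dents*, any two of which share at most $b-2g$ items. For $S\subseteq N$, put

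$$\rho(S)=\min\Big\{|S|,\ b,\ \min_{X\in\mathcal X}\big(|S\setminus X|+b-g\big)\Big\},\tag{7}$$

and in general put $\rho(S)=\rho(S\cap N)$.

This is a matroid rank function of a known kind [BH11b, BKSYY23]. Here is a short proof. The function is monotone and integer-valued, with $0\le\rho(S)\le|S|$, so only submodularity needs checking.

Each term of (7) has the form $|S\setminus X|+\gamma_X$ with $X\in\{\emptyset,N\}\cup\mathcal X$. Counting element by element gives

$$|S\setminus X|+|T\setminus Y|\ge|(S\cap T)\setminus(X\cap Y)|+|(S\cup T)\setminus(X\cup Y)|.$$

Let $X$ and $Y$ attain the minima for $S$ and $T$. If they are nested, this inequality gives $\rho(S)+\rho(T)\ge\rho(S\cap T)+\rho(S\cup T)$ directly. Otherwise they are distinct dents, and

$$\rho(S)+\rho(T)\ge|S\cap T|-(b-2g)+2(b-g)=|S\cap T|+b,$$

which also suffices.

**Valuations.** Fix a position $a$.

- The rank function $\rho_{Z_\ell}$ has as its ground set all markets of level less than $\ell$. Its dents are the bundles $F_{c'}(a,A,\sigma')$ in those markets with $A\cap Q_{(c',\sigma')}=\{a\}$.
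- For $e=(c,\sigma)$ of level $\ell$, obtain $\rho_{e,Z_\ell}$ from $\rho_{Z_\ell}$ by adding market $c$ to the ground set, and adding all bundles $F_c(a,A,\sigma')$ with $\sigma'\ne\sigma$ as dents.

By (F2), these families of dents satisfy the intersection condition. Set $w_{Z_\ell}=\varphi\circ\rho_{Z_\ell}$ and $v_{e,Z_\ell}=\varphi\circ\rho_{e,Z_\ell}$, where $\varphi$ is chosen as follows.

- **For (ii),** $\varphi(h)=h/b$ and $\Delta=g/b$. Then $K=b\le72g^2$.
- **For (iii),** $\varphi(0)=0$, $\varphi(b)=1$, and $\varphi(h)=1/2$ otherwise, with $\Delta=1/2$. Then $K=2g$.

The valuations in (iii) are subadditive, since they are 0 on sets that miss the ground set and lie in $[1/2,1]$ on all other sets. In both cases $\varphi$ is nondecreasing and $\varphi(b-g)=1-\Delta$. Also $n,m\le2^Kg^{O(1)}$, which gives the sizes claimed in Theorem 2.

**Checking (P1).** Adding new markets, with dents inside them, does not change the rank of a subset of the old ground set. By monotonicity, it cannot lower the rank of any set.

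**Checking (P2).** Let $\mathcal I(c,Q)$ consist of the sets $S$ such that $|S\cap F_c(a',A,\sigma')|>b-g$ for some $a',A,\sigma'$ with $A\cap Q=\{a'\}$.

Two witnessing bundles with the same $A$ have the same position. So by (F3), any two witnessing bundles share at least $2g$ items. Each member of $\mathcal I(c,Q)$ omits fewer than $g$ items of its witness. Hence any two members intersect.

Now compare $\rho=\rho_{e,Z_\ell}$ with $\rho'=\rho_{Z_{\ell+1}}$. By monotonicity of $\rho'$, it suffices to consider $S$ inside the ground set of $\rho$. Dents in other markets of level $\ell$ contribute terms of at least $|S|$ to (7), so they can be ignored.

Every remaining dent of $\rho'$ is also a dent of $\rho$, except for the bundles $F=F_c(a,A,\sigma)$ with $A\cap Q_e=\{a\}$. Such a bundle contributes the term $|S|-|S\cap F|+b-g$. This is always at least $|S|-g$, and it is at least $|S|$ unless $S\in\mathcal I(c,Q_e)$.

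Thus $\rho'(S)\ge\rho(S)$ for $S\notin\mathcal I(c,Q_e)$, and $\rho'(S)\ge\rho(S)-g$ always. Moreover, $\rho'(S)>0$ whenever $\rho(S)>0$. This gives (P2) for both choices of $\varphi$.

**Checking (P3).** Serve a bidder with position $a$ and reported label $(c,\sigma)$ if $|A_c|\le g$ and she is the only bidder of her position in $c$. Give her $F_c(a,A_c,\sigma)$. By (F1), this allocation is feasible. She is served with a probability $\beta$ that does not depend on her label, and $\beta\ge1/2$ by (∗).

By (F2), her normalized value for such a bundle is $1-\Delta$ if it is one of her dents, 1 if it lies in her ground set and is not a dent, and 0 otherwise. There are four kinds of report $e'=(c',\sigma')$.

- **Her true label.** The bundle is never a dent, so her expected value is $\beta$.
- **Her own market with another seed.** The bundle is always a dent, so her expected value is $\beta(1-\Delta)\le\beta-\Delta/2$.
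- **A label of lower level.** By (∗), with probability at least $1/2$ she is served and $A_{c'}\cap Q_{e'}=\{a\}$. The bundle is then a dent, so her expected value is at most $\beta-\Delta/2$.
- **Any other label.** Her value is 0.

This proves (P3), and Proposition 6 completes the proof of Theorem 2. ∎
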